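# The ferromagnetic Potts model on sparse Erdős–Rényi graphs: free energy and polynomial-time sampling for every number of colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time sampler and an FPRAS for the $q$-state ferromagnetic Potts and random-cluster models on $G(n,d/n)$. For every $q>2$ and every $d>0$, they work at all temperatures outside a closed set of measure zero. If $d$ exceeds an absolute constant, they work for every $q\ge3$ at every temperature, including the first-order transition. Earlier all-temperature algorithms needed large $d$ and $q\ge d^{\Omega(d)}$. We also prove the Bethe formula for the free energy for all $q\ge2$, all $d$ and all temperatures. Both results come from a theorem on ferromagnetic two-spin systems with fields of mixed signs.

## 1. Introduction

Let $G$ be a graph, $q\ge2$ real, $\beta>0$ and $w=e^\beta-1$. The random-cluster measure gives an edge set $\omega$ probability $w^{|\omega|}q^{k(\omega)}/Z_{\rm RC}$, where $k(\omega)$ is its number of clusters (connected components). For integer $q$, colouring the clusters uniformly gives the Potts measure, whose partition function is also $Z_{\rm RC}$.

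### Previous results

*Algorithms.* The case $q=2$ is tractable on all graphs [JS]. For $q>2$ the problem is #BIS-hard [GJ], and the best algorithm for general sparse graphs takes time $\exp(\tilde O(n^{1/3}))$ [LY]. On random *regular* graphs, Galanis and Štefankovič [GS] recently covered all $q>2$, all degrees and all temperatures, using planted models.

Much less is known on $G(n,d/n)$, where degree fluctuations obstruct planting in the ordered phase. Blanca and Gheissari [BG] cover the high-temperature uniqueness regime. Galanis, Goldberg and Smolarova [GGS] cover all temperatures when $d$ is large and $q\ge d^{\Omega(d)}$. Chen, Galanis, Goldberg, Mifsud, Smolarova and Zhang [C+] reduce the running time to $n^{1+\delta}$ in that regime.

*Free energy.* The Bethe formula is known for $q=2$ [DM], for regular graphs [DMSS, BBC], and in restricted regimes on other tree-like graphs [DMS, CH]. Can and van der Hofstad [CH] prove a Bethe lower bound and identify mixed-sign fields as the obstacle. The formula for $G(n,d/n)$ is recorded as open in [GGS].

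### New results

Call a random model *tractable* if there is a randomised algorithm with the following property, with high probability (whp) over the instance. For every $\varepsilon\in(0,1)$, in time $\mathrm{poly}(n,1/\varepsilon)$, it outputs a sample within total variation distance $\varepsilon$ and, with probability at least $3/4$, a $(1\pm\varepsilon)$-approximation of the partition function. The parameters are fixed. The algorithm may use real arithmetic and finitely many constants that depend on them.

**Theorem 1.** For every real $q>2$ and $d>0$ there is a closed Lebesgue-null set $\mathcal E(q,d)\subset(0,\infty)$ such that the random-cluster model on $G(n,d/n)$ is tractable for every $\beta\notin\mathcal E(q,d)$. There is an absolute constant $d_0$ such that $\mathcal E(q,d)=\emptyset$ for all $q\ge3$ and $d\ge d_0$.

**Theorem 2.** Let $q\ge2$ and $d,\beta>0$. For a law $\nu$ on $[0,1]$, take $p_1,p_2,\dots$ i.i.d. from $\nu$ and an independent $D\sim\mathrm{Poi}(d)$, and put
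$$z_1=\prod_{i\le D}(1+wp_i),\qquad z_0=(q-1)\prod_{i\le D}\Big(1+w\,\frac{1-p_i}{q-1}\Big).$$
On $G(n,d/n)$, in probability,
$$\frac1n\log Z_{\rm RC}\to\max_\nu\Big\{\mathbb E\log(z_0+z_1)-\frac d2\,\mathbb E\log\Big(1+wp_1p_2+\frac{w(1-p_1)(1-p_2)}{q-1}\Big)\Big\},$$
where the maximum is over those $\nu$ for which $z_1/(z_0+z_1)$ has law $\nu$.

The set $\mathcal E(q,d)$ consists of the temperatures at which some maximising $\nu$ is not linearly stable. Coexistence of phases does not by itself make a temperature exceptional.

Two limitations remain. I expect $\mathcal E(q,d)$ to be empty for all $q>2$ and all $d$, but I prove this only in the stated range. The running time is a polynomial whose degree depends on the parameters, so [C+] is faster where it applies.

### Method and credit

The rank-two approximation of Bencs, Borbényi and Csikvári [BBC] replaces the Potts model by a two-spin ferromagnet. We show that it loses only a polynomial factor. We then classify all phases of the two-spin model that have probability $e^{-o(n)}$. This uses Ruozzi's inequality [R], the supermodularity of the Bethe functional (see [WJ]), and a many-replica bound in the spirit of [CPS]. The classification takes the place of planting.

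Annealing in temperature or field could cross a first-order transition. We anneal instead along the edge-to-field interpolation of Franz and Leone [FL], and prove that the chosen phase stays dominant all along it.

For mixing we use canonical paths between two equilibrium samples, an idea of [GS], within the weak Poincaré framework of [HMRW]. We apply it to the two-replica clusters of [CMR].

## 2. Two-spin systems

Fix $A,B>1$. Let $\psi(1,1)=A$, $\psi(0,0)=B$ and $\psi(0,1)=\psi(1,0)=1$, extended bilinearly to $[0,1]^2$. Put $\Gamma=AB$ and $J=\log\Gamma$, so $1\le\psi\le\Gamma$.

An *instance* with parameters $(d,\Lambda)$ has three independent ingredients:

- a multigraph $G=([n],E)$ in which each ordered pair $(u,v)\in[n]^2$ carries $\mathrm{Poi}(d/2n)$ edges;
- i.i.d. fields $h_v$ from a fixed bounded law;
- at each vertex, a Poisson process of *stubs* $p\in[0,1]$ with finite intensity measure $\Lambda$.

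For $x\in\{0,1\}^n$ put
$$\lambda_v(x_v)=e^{h_vx_v}\prod_{p\text{ at }v}\psi(x_v,p),\qquad W(x)=\prod_v\lambda_v(x_v)\prod_{uv\in E}\psi(x_u,x_v).$$
Let $Z=\sum_xW(x)$, $\mu=W/Z$ and $M=\sum_vx_v$.

The model of interest has $\Lambda=0$; stubs serve the interpolation. The graph is simple with probability bounded below, and conditioned on this it is within total variation $o(1)$ of $G(n,d/n)$. So whp statements transfer to $G(n,d/n)$.

Constants $c,C>0$ may change from line to line. *Overwhelming* probability means $1-e^{-cn}$. We use two standard facts.

**(C)** Suppose a function of the instance changes by $O(1)$ when one edge or stub is added or one field is changed. Then for each $\delta>0$ it is within $\delta n$ of its mean with overwhelming probability.

**(L)** For each $\delta>0$, instances with close enough parameters $(d,\Lambda)$ can be coupled so that, with overwhelming probability, they differ in at most $\delta n$ edges and $\max_x|\log W(x)-\log W'(x)|\le\delta n$.

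### The cavity recursion

For a law $\nu$ on $[0,1]$ let $z(x)=\lambda_o(x)\prod_{i\le \mathrm{Poi}(d)}\psi(x,p_i)$, with $p_i$ i.i.d. from $\nu$. Let $T\nu$ be the law of $z(1)/(z(0)+z(1))$. Put
$$K(\nu,\nu')=\iint\log\psi\;\mathrm d\nu\,\mathrm d\nu',\qquad \mathcal P(\nu)=\mathbb E\log(z(0)+z(1))-\frac d2K(\nu,\nu),\qquad \phi=\max_{T\nu=\nu}\mathcal P(\nu).$$
A *maximiser* is a fixed point attaining $\phi$. Write $\preceq$ for the stochastic order and $\|\cdot\|$ for the Wasserstein-1 distance. The map $T$ is monotone. Both $T$ and $\mathcal P$ are jointly continuous in $\nu$ and the parameters, among which we include $A$, $B$ and a common shift of the fields.

Take the Poisson$(d)$ Galton–Watson tree with i.i.d. vertex weights $\lambda_v$, cut at depth $r\ge1$. Replace the weights at depth $r$ by $(1-p,p)$, with $p$ i.i.d. from $\nu$. Call the resulting Gibbs measure the *tree measure*. Its root marginal has law $T^r\nu$. For $z$ at depth $r$ set
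$$\mathrm{Inf}_z=\Pr(x_o=1\mid x_z=1)-\Pr(x_o=1\mid x_z=0)\ge0,\qquad a_r(\nu)=\mathbb E\sum_z\mathrm{Inf}_z .$$
A fixed point is *stable* if $a_r\to0$. The parameters are *non-critical* if every maximiser is stable.

**Theorem 3.**

(a) For all parameters, $\frac1n\log Z\to\phi$ in probability.

(b) If $d>0$, $\Lambda=0$ and the parameters are non-critical, the model is tractable.

(c) For $d>0$, the parameters are non-critical for all shifts of the fields outside a closed null set.

The case $A=B$ is the random-field Ising model.

**Lemma 4.** Fix $r\ge1$. As $\nu',\nu''\to\nu$ and the parameters converge,
$$\|T^r\nu'-T^r\nu''\|\le(\Gamma a_r(\nu)+o(1))\|\nu'-\nu''\|.$$
If $\nu'$ and $\nu''$ are comparable, the left side is also at least $(a_r(\nu)/\Gamma-o(1))\|\nu'-\nu''\|$.

*Proof.* Couple the leaf values optimally, and monotonically in the comparable case. Change them one at a time. The derivative of the root marginal in the value $p$ at a leaf $z$ is
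$$\mathrm{Inf}_z\cdot\frac{Z_0Z_1}{(pZ_1+(1-p)Z_0)^2},$$
where $Z_i$ is the partition function with $x_z=i$ and the weight of $z$ omitted. Since $Z_1/Z_0\in[1/\Gamma,\Gamma]$, the fraction lies in $[1/\Gamma,\Gamma]$. The factor $\mathrm{Inf}_z$ depends continuously on the other leaves and not at all on $p$. Sum over $z$ and use dominated convergence. ∎

At a fixed point this gives $a_{r+r'}\le\Gamma^3a_ra_{r'}$. So $\nu$ is stable if and only if $\Gamma^3a_r<1$ for some $r$, which is an open condition. In that case $T^r$ contracts near $\nu$. Hence *for nearby parameters there is at most one fixed point near a stable one*.

The next lemma is a distributional form of an observation of Koehler [K].

**Lemma 5.** If $T\nu$ is comparable with $\nu$, then
$$\phi\ge\mathcal P(\nu)+\frac{d(\Gamma-1)}{2\Gamma^2}\sum_{j\ge0}\|T^{j+1}\nu-T^j\nu\|^2 .$$

*Proof.* We have $\partial_p\partial_{p'}\log\psi=(\Gamma-1)/\psi^2$. Integration by parts therefore gives
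$$K(\xi,\xi')\ge(\Gamma-1)\Gamma^{-2}\|\xi\|\,\|\xi'\|\tag{1}$$
whenever $\xi$ and $\xi'$ are differences of laws ordered in the same direction.

Let $\xi=T\nu-\nu$ and $\nu_t=\nu+t\xi$. Differentiating the Poisson intensity and using monotonicity of $T$,
$$\partial_t\mathcal P(\nu_t)=d\,K(T\nu_t-\nu_t,\xi)\ge d(1-t)K(\xi,\xi).$$
Integrate over $t\in[0,1]$ and iterate. The monotone sequence $T^j\nu$ converges to a fixed point, where $\mathcal P\le\phi$. ∎

## 3. The Bethe functional

Let $\sigma$ be the logistic function, $f(p)=\log(\psi(1,p)/\psi(0,p))$ and $F=f\circ\sigma$. Then
$$F'(y)=\sigma(y+\log A)-\sigma(y-\log B)\in(0,\tanh(J/4)].\tag{2}$$
So for $s,t\in(0,1)$ there are unique $P,Q\in(0,1)$ with
$$\operatorname{logit}s=\operatorname{logit}P+f(Q),\qquad \operatorname{logit}t=\operatorname{logit}Q+f(P).$$
With $x\sim\mathrm{Ber}(s)$ and $y\sim\mathrm{Ber}(t)$, define
$$g(s,t)=\mathbb E\log\psi(x,Q)+\mathbb E\log\psi(P,y)-\log\psi(P,Q).$$
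This expression is stationary in $P$ and $Q$, so $\partial_sg=f(Q)$. By (2), $Q$ increases strictly with $t$. Thus $g$ is Lipschitz and strictly supermodular, and it extends to $[0,1]^2$.

Write $\mathsf H$ for entropy and $U_v(s)=\mathsf H(s)+s\log\lambda_v(1)+(1-s)\log\lambda_v(0)$. The Bethe functional is
$$\mathcal B(b)=\sum_vU_v(b_v)+\sum_{uv\in E}g(b_u,b_v),\qquad b\in[0,1]^n .$$
Ruozzi [R] proved that the Bethe partition function of a binary model with log-supermodular factors is at most its partition function. Allowing $O(1)$ for each loop, this gives whp
$$\log Z\ge\max_b\mathcal B(b)-o(n).\tag{3}$$

For a probability measure $\rho$ on $\{0,1\}^n$, let $m(\rho)$ be its vector of marginals and let $\gamma(\rho)=n^{-2}\sum_{u,v}|\mathrm{Cov}_\rho(x_u,x_v)|$.

**Lemma 6.** For each integer $k\ge2$, with probability at least $1-e^{-n}$, all $\rho$ simultaneously satisfy
$$\mathsf H(\rho)+\mathbb E_\rho\log W\le\mathcal B(m(\rho))+C(n+|E|)\frac{\log k}{k}+C_k\,n\gamma(\rho).$$

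*Proof.* Let $b\in\{\frac1{2k},\frac3{2k},\dots,1-\frac1{2k}\}^n$, and write $b(x)$ for the product law with these marginals. With $(P,Q)$ associated with $(b_u,b_v)$, put
$$r_{uv}(x)=\frac{\psi(x_u,x_v)\,\psi(P,Q)}{\psi(x_u,Q)\,\psi(P,x_v)}.$$
This has mean $1$ for independent spins with means $b_u,b_v$. Define
$$Y_b=\sum_{x^1,\dots,x^k}\ \prod_{i\le k}\Big[b(x^i)\prod_{e\in E}r_e(x^i)\Big]\exp\Big(-\frac d{2n}\sum_{u,v}\prod_{i\le k}r_{uv}(x^i)\Big).$$
The edges are Poisson, so $\mathbb EY_b=e^{-dn/2}\le1$. With probability at least $1-e^{-n}$, all $k^n$ vectors $b$ therefore have $Y_b\le(ek)^n$.

Given $\rho$, let $b$ be the grid point nearest to $m=m(\rho)$. The Gibbs variational inequality with trial measure $\rho^{\otimes k}$ gives
$$n\log(ek)\ge k\Big[\mathsf H(\rho)+\mathbb E_\rho\log b(x)+\sum_{e\in E}\mathbb E_\rho\log r_e\Big]-\frac d{2n}\sum_{u,v}(\mathbb E_\rho r_{uv})^k .$$
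The terms satisfy

- $-\mathbb E_\rho\log b(x)\le\sum_v\mathsf H(m_v)+n/k$;
- $\mathbb E_\rho\log r_{uv}=\mathbb E_\rho\log\psi(x_u,x_v)-g(m_u,m_v)+O(1/k)$;
- $(\mathbb E_\rho r_{uv})^k\le(1+C/k+C|\mathrm{Cov}_\rho(x_u,x_v)|)^k\le e^C+C_k|\mathrm{Cov}_\rho(x_u,x_v)|$.

Divide by $k$ and add the vertex weights to both sides. ∎

For the rest of this section, treat the instances as a fixed sequence with the following properties.

1. It converges locally to the weighted Galton–Watson tree, with uniformly integrable degrees and stub counts.
2. Inequality (3) holds, and Lemma 6 holds for each $k$ and all large $n$.
3. If $d>1$, the limiting fraction of vertices in non-giant components of size above $k$ tends to $0$ as $k\to\infty$. Also, for each $\epsilon>0$ there is $\delta>0$ such that every split of the giant component into two parts of size at least $\epsilon n$ cuts at least $\delta n$ edges.

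The last assertion is a theorem of Łuczak and McDiarmid [LM]. Every subsequence of random instances has a further subsequence along which 1–3 hold almost surely. Our conclusions therefore hold in probability.

A *decoration* is a random labelling $b_v\in[0,1]$ of the weighted Galton–Watson tree such that the labelled tree is unimodular (satisfies mass transport). Its *value* is
$$\mathbb E\Big[U_o(b_o)+\frac12\sum_{u\sim o}g(b_o,b_u)\Big].\tag{4}$$
Let $\phi^*$ be the supremum of the values. A decoration attaining it is *optimal*.

**Lemma 7.** We have $\frac1n\max\mathcal B\to\phi^*$. Every fixed point $\nu$ gives a decoration of value $\mathcal P(\nu)$, so $\phi\le\phi^*$.

*Proof.* Any sequence of vectors $b$ has a subsequence converging locally to a decoration, and $\mathcal B(b)/n$ converges to its value. This proves the upper bound.

Conversely, take a decoration and let $Q_v(t)$ be the $t$-quantile of $b_v$ given the tree. Among couplings of two given laws, the quantile coupling maximises the expectation of a supermodular function. So the value of $Q(t)$, averaged over $t\in(0,1)$, is at least that of $b$. Fix a $t$ that does at least as well. Now $Q_v(t)$ is a measurable function of the tree rooted at $v$. Approximate it in probability by a continuous function of a finite neighbourhood, and apply that function at each vertex of $G$. This proves the lower bound.

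Given a fixed point $\nu$, Kolmogorov's theorem provides upward messages on the tree that obey the recursion and are i.i.d. with law $\nu$ at each depth, given the tree above. Complete them by the downward belief-propagation messages, and let $b_v$ be the resulting marginals. The two sides of a typical edge are independent copies of the same object, so $b$ is a decoration.

For the edge $ou$, the pair $(P,Q)$ is the pair of messages $(p_{o\to u},p_{u\to o})$. Also
$$U_o(b_o)=\log(z(0)+z(1))-\sum_{u\sim o}\mathbb E_{x\sim \mathrm{Ber}(b_o)}\log\psi(x,p_{u\to o}).$$
The two messages across a typical edge are i.i.d. with law $\nu$. Hence the last sum cancels in expectation against the first two terms of $g$, and (4) equals $\mathcal P(\nu)$. ∎

**Lemma 8.** Let $(b,b')$ be a jointly unimodular pair of optimal decorations. Almost surely $b_v-b'_v$ has the same sign ($+$, $0$ or $-$) at all vertices. On finite trees the sign is $0$.

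*Proof.* An optimal decoration takes values in $(0,1)$, because $\mathsf H$ has infinite slope at the endpoints. It also satisfies
$$D_v:=U_v'(b_v)+\sum_{u\sim v}\partial_1g(b_v,b_u)=0.\tag{5}$$
Indeed, moving each $b_v$ at speed $\operatorname{sgn}(D_v)\,b_v(1-b_v)$ increases the value at rate $\mathbb E|D_o|b_o(1-b_o)$. Equations (5) are the belief-propagation equations, which have a unique solution on a finite tree.

By supermodularity, $b\vee b'$ is optimal too. Suppose $b_v\ge b'_v$, and compare (5) at $v$ for $b$ and for $b\vee b'$. Since $\partial_1g$ increases strictly in its second argument, $b_u\ge b'_u$ at every neighbour $u$. So $\{v:b_v\ge b'_v\}$ is empty or the whole tree. The same holds with $b$ and $b'$ exchanged. ∎

Call a sequence of measures $\rho$ *$\tau$-dominant* if $\rho\le e^{o(n)}\mu$ and $M/n\to\tau$ in $\rho$-probability.

**Proposition 9.** We have $\frac1n\log Z\to\phi^*$. If $\rho$ and $\rho'$ are $\tau$-dominant and $m=m(\rho)$, then $\mathcal B(m)=n\phi^*+o(n)$ and
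$$\sup_{y\in[-1,1]^n}\mathbb E_{\rho'}|y\cdot(x-m)|=o(n).$$

*Proof.* Call a sequence of vectors *near-optimal* if $\mathcal B(b)=n\phi^*+o(n)$. We first claim that near-optimal $b,b'$ with the same limiting average satisfy $\|b-b'\|_1=o(n)$.

Take a joint local limit. If the claim fails, Lemma 8 and the equality of the means show that both signs $+$ and $-$ have positive probability, and only on infinite trees. For small $\epsilon$, the set $\{v:b_v>b'_v+\epsilon\}$ and its complement then each contain at least $cn$ vertices of the giant component, with $c$ independent of $\epsilon$. By Lemma 8, the density of edges between them tends to $0$ with $\epsilon$. This contradicts property 3.

Next use the pinning lemma [Mo, RT]. Condition any measure $\rho$ on the spins of $t$ uniformly random vertices, with $t$ uniform below $\sqrt n$ and the spins drawn from $\rho$. The lemma states that the resulting measure $\tilde\rho$ has $\mathbb E\gamma(\tilde\rho)\to0$. Also $\tilde\rho\le n2^t\rho$ with probability at least $1-1/n$.

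If $\rho\le e^{o(n)}\mu$, Lemma 6 therefore gives, for all but $o(1)$ of the pinnings,
$$\mathcal B(m(\tilde\rho))\ge\log Z-\mathrm{KL}(\tilde\rho\,\|\,\mu)-o(n)=\log Z-o(n).$$
Taking $\rho=\mu$ and using (3) and Lemma 7 proves the first assertion.

If $\rho$ is $\tau$-dominant, the vectors $m(\tilde\rho)$ are typically near-optimal with average $\tau+o(1)$. By the claim, they are all within $o(n)$ of each other, hence of their mean $m$, and likewise of the vectors $m(\tilde\rho')$. Finally, $\mathbb E_{\tilde\rho'}|y\cdot(x-m(\tilde\rho'))|\le n\sqrt{\gamma(\tilde\rho')}$. ∎

## 4. The dominant phases

Take independent samples $x,x'$ from $\mu$, with magnetisations $M,M'$. An edge $uv$ is *aligned* if $x_u=x_v\ne x'_u=x'_v$. Declare each aligned edge *open* independently with probability $1-1/\Gamma$, and let $\omega$ be the set of open edges. Write $\langle\cdot\rangle$ for the law of $(x,x',\omega)$ given the instance, and $\mathbf P$ for the joint law.

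The probability of a triple has the form
$$c(x+x')\,(\Gamma-1)^{|\omega|}\,\mathbf 1\{\text{all edges of }\omega\text{ are aligned}\}.\tag{6}$$
So exchanging $x$ and $x'$ on an open cluster preserves it. Consequently the probability that distinct $u,v$ are joined by an open path is $\langle(x_u-x'_u)(x_v-x'_v)\rangle=2\,\mathrm{Cov}(x_u,x_v)$.

Fix integers $R,\Delta\ge1$. Let $N$ count the directed open self-avoiding paths with $R$ edges whose vertices all have degree at most $\Delta$ in $G$. Adding an edge changes $N$ by $O(1)$.

**Proposition 10.** Let $\tau\in[0,1]$, $\alpha\ge0$ and $\Xi=|M-\tau n|+|M'-\tau n|+|N-\alpha n|$. At least one of the following holds.

(i) $\mathbf P(\Xi\le cn)\le e^{-cn}$ for some $c>0$ and all large $n$.

(ii) There is a fixed point $\nu$ with mean $\tau$, with $\mathcal P(\nu)=\phi^*$ and with $a_R(\nu)\ge\alpha$.

*Proof.* Fact (C) applies to $\Psi=\log\langle e^{-\Xi}\rangle\le0$. So if $\limsup\mathbb E\Psi/n<0$, then (i) holds. Otherwise, pass to a subsequence and choose $t_n\to0$ with $\mathbb E\Psi=o(t_nn)$.

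*Tilting.* Let $\rho$ be the law of $(x,x',\omega)$ tilted by $e^{-t_n\Xi}$. Its density is at most $e^{-\Psi-t_n\Xi}$. So, in probability, the density is at most $e^{o(n)}$, and $\Xi=o(n)$ under $\rho$.

The laws of $x$ and of $x'$ under $\rho$ are thus $\tau$-dominant. So is the conditional law of $x$ given $x'$ for most $x'$, because $\rho(x')\ge\mu(x')/n$ with $\rho$-probability at least $1-1/n$. Let $m$ be the vector of marginals of $x$. Apply Proposition 9 first to $x$ given $x'$, and then to $x'$. For every function $\chi$ on $\{0,1\}^2$, extended bilinearly, we get
$$\sup_{y\in[-1,1]^n}\mathbb E_\rho\Big|\sum_vy_v\big(\chi(x_v,x'_v)-\chi(m_v,m_v)\big)\Big|=o(n).\tag{7}$$

*Local description.* Let $\nu_n$ be the empirical law of the $m_v$. Along a further subsequence it converges in distribution to a random law $\boldsymbol\nu$ with mean $\tau$.

Fix $r\ge1$ and a uniform vertex $o$. Delete the vertices at distance less than $r$ from $o$ to get $G'$, and define $\rho'$ from $G'$ by the same tilt. The deletion changes $\Xi$ by a tight amount, and $t_n\to0$. Hence, up to a factor $1+o(1)$, $\rho$ is obtained from $\rho'$ by attaching the weights of the deleted vertices and edges and normalising.

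In particular, $\rho'$ has density bounded in probability with respect to the marginal of $\rho$ on $G'$. So it satisfies (7), and its marginals $m'$ are within $o(n)$ of $m$ in $\ell^1$.

Given $G'$ and the shape of the ball, the vertices at distance $r$ are uniformly random distinct vertices of $G'$. Under $\rho'$, their spin pairs are asymptotically independent with laws $\mathrm{Ber}(m'_z)^{\otimes2}$. To see this, split off one vertex at a time and choose the $y_v$ in (7) to be the signs of the errors.

The weighted ball is asymptotically independent of $\nu_n$, by local convergence in probability. Therefore, given $\boldsymbol\nu$, the law of $(x,x',\omega)$ on the ball converges to that built from two independent samples of the tree measure with boundary law $\boldsymbol\nu$.

*Conclusion.* Take $r=1$. Given $\boldsymbol\nu$, the limit of $m_o$ has law $T\boldsymbol\nu$. It also has law $\boldsymbol\nu$, because $o$ is uniform. So $T\boldsymbol\nu=\boldsymbol\nu$.

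The computation in Lemma 7 now gives $\mathbb E\mathcal B(m)/n\to\mathbb E\mathcal P(\boldsymbol\nu)$. By Proposition 9 this limit is $\phi^*$. Since $\mathcal P\le\phi^*$ at fixed points, $\mathcal P(\boldsymbol\nu)=\phi^*$ almost surely.

Finally take $r=R$. On the tree, the path from $o$ to $z$ is open with probability $2\,\mathrm{Cov}(x_o,x_z)\le\mathrm{Inf}_z$. Hence $\alpha\le\mathbb E\,a_R(\boldsymbol\nu)$, and (ii) follows. ∎

**Corollary 11.**

(a) $\phi=\phi^*$. Hence Theorem 3(a) holds, and $\phi$ is continuous in the parameters.

(b) If a closed set $S$ contains no mean of a maximiser, then $\mathbf P(M/n\in S)\le e^{-cn}$.

(c) If the maximiser is unique, the empirical law of the marginals of $\mu$ converges to it in probability.

*Proof.* By Cauchy–Schwarz, $\mathbf P(M/n\in S)^2\le(n+1)\,\mathbf P(M=M'\in nS)$. If (i) holds for all $\tau\in S$ and all $\alpha$, compactness makes the right side exponentially small.

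This is impossible for $S=[0,1]$. So (ii) holds for some $\tau,\alpha$, which gives $\phi=\phi^*$. Continuity follows because $\frac1n\mathbb E\log Z$ is equicontinuous in the parameters. Part (b) follows from the same inequality.

In (c), $\mu$ is itself $\tau$-dominant by (b), and the proof of Proposition 10 applies with no tilt. ∎

By continuity of $\phi$, limits of maximisers are maximisers. Thus non-criticality is an open condition.

**Lemma 12.** Let $d>0$. Any two maximisers are comparable. Every maximiser has $a_r\le3\Gamma$ for all $r$.

*Proof.* Let $\nu,\nu'$ be maximisers. By Schauder's theorem, some coupling $(p,p')$ of them is fixed when the recursion is applied to both coordinates on the same tree. As in Lemma 7, it gives a joint pair $(b,b')$ of optimal decorations.

Suppose that $\operatorname{logit}p-\operatorname{logit}p'$ exceeds $\epsilon$ with positive probability and is below $-\epsilon$ with positive probability. With positive probability the tree consists of a bare path of length $2\ell$ centred at the root, with subtrees at its ends $u,v$ whose upward messages are of these two kinds. By (2), the two fields sent down the path to either end differ by at most $J\tanh(J/4)^{\ell-1}$. For large $\ell$ we get $b_u>b'_u$ and $b_v<b'_v$, contrary to Lemma 8. So $p\le p'$ almost surely or $p\ge p'$ almost surely.

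Now suppose $a_r(\nu)>3\Gamma$. Raise all fields by $\epsilon$, and let $\nu_j$ be the increasing sequence of iterates of $\nu$. Put $e_j=\|\nu_{j+1}-\nu_j\|$, so that $e_0>0$ and $\|\nu_k-\nu\|=\sum_{j<k}e_j$.

By Lemma 4 there is $\delta>0$, independent of small $\epsilon$, such that $e_{j+r}\ge2e_j$ whenever $\|\nu_{j+1}-\nu\|\le\delta$. So there is a last $k$ with $\|\nu_k-\nu\|\le\delta$. Summing over $j<k$ gives $\sum_{j<k}e_j\le\sum_{k\le j<k+r}e_j$. Hence some $e_j\ge\delta/2r$. Apply Lemma 5 and let $\epsilon\to0$ to get $\phi>\mathcal P(\nu)$, a contradiction. ∎

The next proposition supplies the annealing path.

**Proposition 13.** Let $\nu$ be a maximiser at $(d,0)$, with $d>0$ and mean $\tau$. For $0<s\le1$, it is the unique maximiser at $((1-s)d,\ sd\nu)$, and it is stable there. For every $s\in[0,1]$ and $\delta>0$, with overwhelming probability,
$$\mu(|M/n-\tau|\le\delta)\ge e^{-\delta n}.\tag{8}$$

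*Proof.* For a law $\nu'$ put $\bar\nu=(1-s)\nu'+s\nu$ and $\xi=\nu'-\nu$. With subscripts indicating $s$, the definitions give $T_s\nu'=T_0\bar\nu$ and
$$\mathcal P_s(\nu')-\mathcal P_s(\nu)=\mathcal P_0(\bar\nu)-\phi_0-\frac d2\,s(1-s)K(\xi,\xi).\tag{9}$$

In particular $\nu$ is fixed by every $T_s$. Its tree measure at $s$ arises from that at $0$ by cutting each edge with probability $s$ and replacing the severed subtree by its message. So $a_r$ is multiplied by $(1-s)^r$. By Lemma 12, $\nu$ is stable for $s>0$.

Let $0<s<1$, and let $\nu'\ne\nu$ be a fixed point of $T_s$ comparable with $\nu$. Then $T_0\bar\nu=\nu'$ is comparable with $\bar\nu$, so $\mathcal P_0(\bar\nu)\le\phi_0$ by Lemma 5. By (1) and (9), $\mathcal P_s(\nu')<\mathcal P_s(\nu)$. With Lemma 12, this shows that whenever $\nu$ is a maximiser at $s$, it is the only one. At $s=1$ it is the only fixed point.

The set of $s\in(0,1]$ at which $\nu$ is a maximiser is relatively closed, by continuity. It is also open: maximisers at nearby $s$ are close to $\nu$, so they equal $\nu$ by stability. Hence it is all of $(0,1]$.

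Corollary 11(b) gives (8) for $s>0$. Fact (L) extends it to $s=0$. ∎

## 5. The algorithm: proof of Theorem 3(b)

The maximisers form a compact set of isolated points, so there are finitely many. By Lemma 12 their means are distinct. Partition $[0,1]$ into intervals, each containing exactly one of these means, in its interior.

Fix one maximiser $\nu$ and its interval $I$. Put $\Omega=\{x:M/n\in I\}$ and $\hat\mu=\mu(\cdot\mid\Omega)$. Let $\partial\Omega$ be the set of configurations in $\Omega$ that can leave it by one spin flip. It suffices to sample from $\hat\mu$ and to approximate $\sum_{x\in\Omega}W(x)$, since the intervals can then be mixed with their estimated weights.

Choose constants in this order:

- $\kappa=\max(1,d\Gamma^2)$ and $\epsilon_0=1/(8\kappa)$;
- $R$ with $a_R(\nu)\le\epsilon_0/4$;
- $D$ with $(R+1)\kappa^{R+D+1}/D!\le1/4$, and $\Delta=2D+1$.

### Step 1: estimates along the path

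At each point of the path of Proposition 13, including $s=0$, Proposition 10 and Corollary 11(b) show that $\mathbf P(x\in\partial\Omega)$ and $\mathbf P(x,x'\in\Omega,\ N>\epsilon_0n/2)$ are exponentially small. Combine this with (8) and (L). Throughout a neighbourhood of that point, with overwhelming probability,
$$\mu(\partial\Omega)+\big\langle\mathbf 1\{x,x'\in\Omega,\ N>\epsilon_0n\}\big\rangle\le e^{-cn}\mu(\Omega)^2.\tag{10}$$
By compactness, there is a finitely supported law $\eta$ close to $\nu$ such that (10) holds uniformly along $((1-s)d,\ sd\eta)$, $0\le s\le1$.

In Steps 2 and 3 we fix such an $s$ and draw $x,x'$ from $\hat\mu$.

### Step 2: open paths are short

Call a triple $(x,x',\omega)$ *$L$-good* if every open self-avoiding path, including a single vertex, has total $G$-degree at most $L$.

**Lemma 14.** For $L\le n$, the probability over the instance and the triple that the triple is not $L$-good is at most $Cne^{-cL}$.

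*Proof.* Adding an edge multiplies $\hat\mu(x)\hat\mu(x')$ by at most $\Gamma^2$. By the Mecke formula for Poisson processes, we can therefore bound expected counts as follows. Delete a specified set of distinct edges, pay $\kappa/n$ for each, sum over their endpoints, and evaluate the remaining conditions on the reduced configuration, which has the original law.

We count open paths with $j(R+1)$ vertices on the event $N\le\epsilon_0n$. Split such a path into $j$ blocks of $R+1$ vertices. Call a block *heavy* if it contains a vertex of degree above $\Delta$, and choose one such vertex in each heavy block. Each chosen vertex has at least $2D$ half-edges off the path. By Hall's theorem, we can assign $D$ incident off-path edges to each, all distinct.

Delete the $j-1$ edges between blocks, the path edges inside heavy blocks, and the assigned edges. For $j\le cn$ the reduced configuration has $N\le2\epsilon_0n$, which bounds the number of choices for each light block. A heavy block contributes at most $n(R+1)\kappa^{R+D}/D!$. So the expected count is at most
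$$(\kappa/n)^{j-1}\Big(2\epsilon_0n+n(R+1)\kappa^{R+D}/D!\Big)^j\le n2^{-j}.$$
By (10), the event $N>\epsilon_0n$ has exponentially small probability.

The expected number of paths in $G$ with at most $\ell$ vertices that meet more than $C'\ell$ further edges is at most $\ell n\kappa^\ell\Pr(\mathrm{Poi}(d\ell)>C'\ell)$. For a large constant $C'$ this is at most $n2^{-\ell}$. Take $\ell=j(R+1)$, with $j$ a small multiple of $L$. ∎

### Step 3: a weak Poincaré inequality

Let $\mathcal D$ be the Dirichlet form of the lazy single-site Metropolis chain for $\hat\mu$.

**Lemma 15.** For $L\le cn$ there is a function $\zeta\in[0,1]$ of the instance, with $\mathbb E\zeta\le Cne^{-cL}$, such that for all $\Phi:\Omega\to\mathbb R$,
$$\operatorname{Var}_{\hat\mu}\Phi\le t_L\,\mathcal D(\Phi)+\zeta\,(\max\Phi-\min\Phi)^2,\qquad t_L=Cn^3(8\Gamma)^L .$$

*Proof.* Given an $L$-good triple, order the vertices of $\{x\ne x'\}$ by a depth-first search of $\omega$, breaking ties by vertex labels. Exchange the two spins at these vertices one at a time. This gives a sequence of pairs $(y,y')$ from $(x,x')$ to $(x',x)$, with $y+y'$ constant.

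Let $S$ be the set of open edges between exchanged and unexchanged vertices at some moment. Every edge of $S$ meets the current search stack, which is an open path. So $|S|\le L$.

For each starting vertex and length, at most $2^L$ paths have total degree at most $L$, since simple random walk follows each with probability at least $2^{-L}$. So there are at most $n(L+1)4^L\le n8^L$ choices for the stack and $S$.

These data and the triple $(y,y',\omega\setminus S)$ determine $\omega$, then the search order, and then $(x,x')$. All edges of $\omega\setminus S$ are aligned for $(y,y')$. By (6), the original triple has at most $\Gamma^L$ times the weight of this one. So, for each pair $(y,y')$, the good triples whose sequence visits it have total probability at most
$$2n(8\Gamma)^L\,\mu(y)\mu(y')/\mu(\Omega)^2.\tag{11}$$

Discard the triples that are not good, and those for which $y$ or $y'$ visits $\partial\Omega$. Let $\zeta$ be their total probability. Lemma 14, (10) and (11) give the bound on $\mathbb E\zeta$ when $L\le cn$.

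For the remaining triples, both $y$ and $y'$ stay in $\Omega$. By (11), those that use a given move $y\to\tilde y$ have probability at most $2n(8\Gamma)^L\min(\hat\mu(y),\hat\mu(\tilde y))$. The stationary flow of the chain along this move is $\min(\hat\mu(y),\hat\mu(\tilde y))/2n$. Now write $\operatorname{Var}\Phi=\frac12\mathbb E(\Phi(x)-\Phi(x'))^2$ and apply Cauchy–Schwarz along the sequences, which have length at most $n$. ∎

A lazy reversible chain $P$ satisfies $\operatorname{Var}(P\Phi)\le\operatorname{Var}\Phi-\mathcal D(\Phi)$ and does not increase oscillation. So from a start with density at most $\Upsilon$, its total variation error after $Lt_L$ steps is at most
$$\Upsilon\,(e^{-L/2}+\sqrt\zeta).\tag{12}$$

### Step 4: annealing

Given $G$ and the fields, generate stubs of intensity $d\eta$ at every vertex. Give each edge and each stub an independent uniform label in $[0,1]$. At time $s$, keep the edges with label above $s$ and the stubs with label at most $s$. This is an instance with parameters $((1-s)d,\ sd\eta)$.

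At $s=1$ there are no edges, so dynamic programming samples from $\hat\mu$ and computes its normaliser exactly. Decrease $s$ to $0$ in steps of $1/n$, running $Lt_L$ Metropolis steps after each decrease.

The $i$th decrease changes $D_i\sim\mathrm{Poi}(3d/2)$ edges and stubs, so consecutive measures have relative density at most $\Gamma^{2D_i}$. The errors (12) add. By Cauchy–Schwarz, their sum has expectation at most $Cn^2e^{-cL}$.

By Markov's inequality and a union bound, whp the input is such that the conditional expected error is at most $n^4e^{-cL}$ for all $L\le cn$. Take $L=C\log(n/\varepsilon)$. If this exceeds $cn$, exhaustive enumeration already takes time $\mathrm{poly}(n/\varepsilon)$. This gives the sampler.

For counting, fix the stubs and labels. For whp inputs, with probability at least $0.99$, all $D_i\le\log n$ and the total error is below any prescribed power of $\varepsilon/n$ (after enlarging $C$). The ratio of consecutive normalisers is the expectation of a ratio of weights that lies in $[n^{-J},n^J]$. Estimate each of these from polynomially many independent runs, and multiply. Taking medians amplifies the success probability. This proves Theorem 3(b). ∎

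## 6. From two spins to $q$ colours

From now on take
$$A=1+w,\qquad B=1+\frac w{q-1},\qquad h_v=h:=-\log(q-1),\qquad\Lambda=0.\tag{13}$$
We reuse $\omega$ for the following edge set, as in [BBC]. Given $x\sim\mu$, open each edge with both spins $1$ with probability $1-1/A$, and each edge with both spins $0$ with probability $1-1/B$.

Let $\mathrm{cyc}(S)$ be the cyclomatic number of a cluster $S$ (edges minus vertices plus one). Summing over $x$ shows that $\omega$ has probability
$$\frac{w^{|\omega|}}{(q-1)^nZ}\prod_S\Big(1+(q-1)^{1-\mathrm{cyc}(S)}\Big),\tag{14}$$
where the two summands correspond to spin $1$ and spin $0$ on $S$.

A tree cluster has factor exactly $q$. Every other cluster has a factor in $[1,q]$. Let $\mathcal L(\omega)$ count the clusters that contain a cycle. The ratio $r(\omega)$ of the random-cluster weight to the unnormalised weight in (14) thus lies in $[1,q^{\mathcal L(\omega)}]$.

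**Lemma 16.** Whp, the random-cluster measure on $G$ gives the event $\mathcal L>\ell$ probability at most $n^C2^{-\ell}$, for every $\ell$.

*Proof.* Condition on $|E|=O(n)$, so that the edges are i.i.d. uniform ordered pairs. Let $P_\ell$ be the joint probability that $\mathcal L=\ell$.

For a cluster $S$, let $b(S)$ be its number of non-bridge edges. Take non-bridge open edges $(u,v)$ and $(u',v')$ in distinct clusters $S,S'$, and replace them in both $G$ and $\omega$ by $(u,v')$ and $(u',v)$. This merges the clusters into one with $b(S)+b(S')$ non-bridge edges, including the two new ones. It decreases $\mathcal L$ by one.

The switch divides the weight by $q$ and changes $Z_{\rm RC}$ by a factor of at most $q^2$. So the joint probability falls by a factor of at most $q^3$.

Give the switch weight $(b(S)+b(S'))^{-2}$. The numbers $b(S)$ fall into $k=O(\log n)$ dyadic classes. Each ordered pair of clusters in one class contributes at least $2/9$. Hence the total weight leaving a configuration with $\mathcal L=\ell$ is at least $\frac29\ell(\ell/k-1)$.

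A switch is undone by naming its two edges. So the total weight entering a configuration with $\mathcal L=\ell-1$ is at most $\ell-1$. Therefore
$$\tfrac29\,\ell(\ell/k-1)P_\ell\le q^3(\ell-1)P_{\ell-1},$$
and $P_\ell\le P_{\ell-1}/2$ for $\ell\ge10q^3k$. Markov's inequality and a union bound over $\ell\le n$ finish the proof. ∎

It follows that whp
$$(q-1)^nZ\le Z_{\rm RC}\le n^C(q-1)^nZ .$$
With Theorem 3(a), this **proves Theorem 2**.

Suppose now that the parameters (13) are non-critical. Put $\ell=C\log(n/\varepsilon)$. Draw $\omega$ from (14) using Theorem 3(b), with accuracy a sufficiently high power of $\varepsilon/n$. Accept it with probability $q^{-\ell}r(\omega)\mathbf 1\{\mathcal L\le\ell\}$.

For exact proposals, the acceptance probability is at least $q^{-\ell}/2$, which is inverse polynomial. The accepted sample has the random-cluster law conditioned on $\mathcal L\le\ell$, an event of probability at least $1-\varepsilon/10$. Estimating the acceptance probability and $Z$ also approximates $Z_{\rm RC}$. So the random-cluster model is tractable.

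Let $\mathcal E(q,d)$ be the set of $\beta$ for which (13) is critical. It is closed. To prove Theorem 1, it remains to show that it is null, and empty for large $d$.

## 7. Critical temperatures

### The critical set is null

**Lemma 17.** Let $t$ be either the field shift or the parameter $\beta$ in (13), and let $\phi$ be twice differentiable at $t$. Suppose a maximiser $\nu$ satisfies $T_{t-\epsilon}\nu\preceq\nu\preceq T_{t+\epsilon}\nu$ and $\|T_{t+\epsilon}\nu-\nu\|\ge c\epsilon$ for small $\epsilon>0$. Then $\nu$ is stable.

*Proof.* For fixed $\nu$, the function $\mathcal P_t(\nu)$ is $C^2$ in $t$. Lemmas 4 and 5 give, for every $r$, as $\epsilon\to0$,
$$\frac{\phi(t+\epsilon)+\phi(t-\epsilon)-2\phi(t)}{\epsilon^2}\ge-C+c\sum_{j=1}^ra_j^2-o(1),$$
with $c,C$ independent of $r$. So $\sum_ja_j^2<\infty$. ∎

For the field shift, the hypotheses on $\nu$ always hold. Also $\phi$ is convex in the shift, hence twice differentiable almost everywhere. This **proves Theorem 3(c)**. For $\beta$ we need one more fact.

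**Lemma 18.** For $q>2$, every maximiser for (13) is supported on $[1/q,1]$.

*Proof.* By Lemma 5, the mean of any maximiser is a subgradient of $\phi$ in the field shift. By Lemma 12, the maximiser $\nu_\epsilon$ at shift $-\epsilon$ is therefore unique for almost every $\epsilon>0$. As $\epsilon\to0$, it tends to the maximiser at shift $0$ with the least mean, which lies below all the others. By Corollary 11(c), it suffices to show that the marginals $m_v$ at shift $-\epsilon$ satisfy
$$\frac1n\,\mathbb E\sum_v(1/q-m_v)_+\to0\quad\text{as }\epsilon\to0,\text{ uniformly in }n.\tag{15}$$

Given $\omega$, a cluster $S$ has spin $0$ with odds $(q-1)^{1-\mathrm{cyc}(S)}e^{\epsilon|S|}$. Put $k=\lceil\epsilon^{-1/2}\rceil$. Call a cluster *bad* if it has spin $0$ and at least $k$ vertices, and let $\alpha$ be the expected fraction of vertices in bad clusters. Smaller clusters have spin $1$ with probability at least $e^{-\epsilon k}/q$. So the left side of (15) is at most $\epsilon k+\alpha$.

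Since $q>2$, the odds also give $\mathrm{cyc}(S)\Pr(S\text{ has spin }0\mid\omega)\le C(1+\epsilon|S|)$. Hence
$$\mathbb E\sum_{S\text{ bad}}\mathrm{cyc}(S)\le C(1/k+\epsilon)n.\tag{16}$$

We bound $\alpha$ by the Burton–Keane count [BK]. Call $v$ a *fork* if it has spin $0$ and exactly three edges, all open, each leading to a cluster of $\omega-v$ with at least $k$ vertices.

A cluster $S$ has at most $|S|/k+4\,\mathrm{cyc}(S)$ forks. To see this, take a spanning tree and mark the endpoints of the omitted edges. Give each vertex mass $1/k$, plus $1$ if it is marked. At an unmarked fork, all three branches of the tree have mass at least $1$. If there are $t\ge1$ such forks, there are $t+2$ disjoint such branches. So $t$ is at most the total mass, which proves the bound.

By (16), the expected fraction of forks is at most $C\sqrt\epsilon$ in any graph.

Now add a new vertex, with the same edge intensities. With probability at least $c$ it has exactly three edges, to uniformly random old vertices, and it changes the law of the old configuration by a bounded factor. By Jensen's inequality it is a fork with probability at least $c\alpha^3$. By symmetry, this probability is the expected fraction of forks in the enlarged graph. So $\alpha^3\le C\sqrt\epsilon$, and (15) follows. ∎

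For (13) we have
$$f(p)=\log(1+wp)-\log\Big(1+w\,\frac{1-p}{q-1}\Big).$$
This vanishes at $p=1/q$ and has positive derivative in $\beta$ for $p>1/q$. By Lemma 18, every maximiser other than $\delta_{1/q}$ satisfies the hypotheses on $\nu$ in Lemma 17. Moreover $\phi$ is convex in $\beta$, because $\log A$ and $\log B$ are.

For the fixed point $\delta_{1/q}$, the spins along a path form a Markov chain with second eigenvalue $\theta=w/(w+q)$. So $a_r=(d\theta)^r$. By Lemma 12, it can be a maximiser without being stable only if $d\theta=1$.

Hence $\mathcal E(q,d)$ is null.

### The critical set is empty for large $d$

Suppose there is a sequence of parameters with $d\to\infty$ and $q\ge3$, each having a maximiser $\nu$ that is not stable. We pass to subsequences freely. Constants in this subsection do not depend on $q,d,\beta$.

Let $\tau$ be the mean of $\nu$, and put
$$\beta'=\log B\le\beta,\qquad\Theta=dJ=d(\beta+\beta'),\qquad h'=h+\tfrac d2(\beta-\beta').$$
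For $p\sim\nu$, the variable $Y=\operatorname{logit}p$ has the law of $h+\sum_{i\le\mathrm{Poi}(d)}f(p_i)$. By Lemma 18, $0\le f(p_i)\le\beta$.

We use two inequalities. First, let $S=d\,\mathbb E\sup_{|y|\le\beta}F'(Y+y)$. Multiplying derivatives along a path of the tree gives $a_r\le\Theta S^{r-1}$. So
$$S\ge1.\tag{17}$$

Second, by Chernoff's inequality and a union bound, whp every set of $tn$ vertices spans $\frac d2t^2n+O(\sqrt d\,n)$ edges. Together with (8), this gives
$$\Phi(\tau)\ge\max_t\Phi(t)-C\Theta/\sqrt d,\qquad\text{where }\ \Phi(t)=\mathsf H(t)+h't+\tfrac\Theta2\big(t-\tfrac12\big)^2.\tag{18}$$

**Case 1: $\Theta$ is bounded.** Then $J\to0$ and $\operatorname{Var}Y\le d\beta^2\to0$. So $S=\Theta\tau(1-\tau)+o(1)$. By (17), $\tau$ stays away from $0$ and $1$, and then $h'$ is bounded by (18).

In the limit, $\tau$ is an interior maximum of $\Phi$ with $\Phi''(\tau)\ge0$. Thus $\Phi'=\Phi''=\Phi'''=0$ there, which forces $\tau=1/2$, $\Theta=4$ and $h'=0$. But $w\to0$ and $\Theta\to4$ give
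$$h'=-\log(q-1)+\frac{2(q-2)}q+o(1)\le\frac23-\log2+o(1),$$
and $\frac23-\log2<0$. This is a contradiction.

In the remaining cases $\Theta\to\infty$. By (2), $F'(y)\le\min(1,Je^{\beta-|y|})$. Also $\Pr(|Y-\mathbb EY|\ge\epsilon\Theta)\le2e^{-c_\epsilon d}$. If $|\mathbb EY|\ge2\epsilon\Theta$ for a fixed $\epsilon>0$, these bounds give $S\to0$. So (17) forces
$$\mathbb EY=h'+d\big(\mathbb Ef(p)-\tfrac12(\beta-\beta')\big)=o(\Theta).\tag{19}$$

**Case 2: $w>q$.** Here $d\theta>1$, so $\nu\ne\delta_{1/q}$ by Lemma 12. Let $X=Y-h\ge0$. Then
$$f(p)=\log\Big(1+\frac{w(e^X-1)}{e^X-1+w+q}\Big)\ge\tfrac13\min(X,\beta).$$
Put $\chi=1-\mathbb Ee^{-X/\beta}>0$. The Laplace transform of the compound Poisson law gives
$$1-\chi=\exp\big(-d\,\mathbb E(1-e^{-f(p)/\beta})\big)\le e^{-d\chi/4}.$$
Hence $\chi\to1$, and so eventually $\mathbb Ef(p)\ge\beta/4$. Since $h\ge-\beta$, we get $\mathbb EY\ge d\beta/4-\beta$, contrary to (19).

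**Case 3: $w\le q$ and $\Theta\to\infty$.** By (18), either $\tau\to1$ and $h'\ge-o(\Theta)$, or $\tau\to0$ and $h'\le o(\Theta)$.

Suppose $\tau\to1$. Since $B\le5/2$, we have $f(p)\ge\beta p-2\beta'(1-p)$. So $\mathbb Ef(p)=\beta-o(\beta)$ and $\mathbb EY\ge\Theta/2-o(\Theta)$, contrary to (19).

Suppose $\tau\to0$. Then $q\to\infty$ by Lemma 18, and $w\le q$ gives $\beta'=o(\beta)$. By (19), eventually $\mathbb Ef(p)\ge\beta/3$.

If $\beta\le1$, this contradicts $\mathbb Ef(p)\le w\tau\le2\beta\tau$.

If $\beta>1$, then $Y$ has jumps at most $\beta$ and variance at least $d\beta^2/9$. The central limit theorem gives $|Y|/\beta\to\infty$ in probability. Since $\Pr(Y\ge0)\le2\tau\to0$, in fact $Y/\beta\to-\infty$. Then $f(p)\le\min(\beta,e^{\beta+Y})$ gives $\mathbb Ef(p)=o(\beta)$, again a contradiction.

All cases are impossible, so $d_0$ exists. This **proves Theorem 1**. ∎
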